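\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Sn{\mathbb S^n}
\def\mc{\mathcal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\begin{frontmatter}
\title{Regularity of Enclosed Hypersurfaces of Maximal Affine Area in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the convex bodies of largest affine surface area inside a given convex body $K\subset\R^{n+1}$. For every $n\ge2$ we prove that they are $C^{1,1}$ and uniformly convex when $K$ is uniformly convex. For arbitrary $K$ they are real analytic away from $\partial K$, and for generic $K$ there is only one of them.
\end{abstract}

\begin{keyword}
Affine surface area\sep fourth order obstacle problem\sep linearized Monge--Amp\`ere equation.
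\MSC[2020] 53A15\sep 35J96\sep 52A40
\end{keyword}
\end{frontmatter}

\section{Introduction}

The regularity of hypersurfaces which maximize the affine area is a basic question of affine geometry. Given a convex body $K\subset\R^{n+1}$, call a convex body $L\subset K$ a \emph{maximizer in $K$} if its affine surface area is the largest possible. B\'ar\'any \cite{B1}, \cite{B2} showed that in the plane the maximizer is unique, and that it is the limit shape of convex lattice polygons and of random points in convex position in $K$. In \cite{B3} he pointed to uniqueness as an obstacle to extending this theory to higher dimensions. Later Sheng, Trudinger and Wang \cite{STW} proved that maximizers in $\R^3$ are $C^{1,\alpha}$, and that they are $C^{1,1}$ if $K$ is uniformly convex; see \cite{LZ} for related obstacle problems for graphs. To our knowledge the regularity problem has remained open for all $n\ge3$. Estimates for the maximal value are given in \cite{GHSW}, and Schneider \cite{S2} proved that a body of elliptic type is the only maximizer in itself.

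In this paper we extend the $C^{1,1}$ theorem of Sheng, Trudinger and Wang to all dimensions. Let $h$ be the support function of $L$, let $r_{ij}=h_{ij}+h\delta_{ij}$ on the sphere $\Sn$, and let $(U^{ij})$ be the cofactor matrix of $(r_{ij})$. Formally, a maximizer solves the fourth order variational inequality
\begin{equation}\label{VI}
h\le h_K,\qquad \sum_{i,j}U^{ij}(\phi_{ij}+\phi\delta_{ij})\ge0,\qquad \phi=\det(r_{ij})^{-\frac1{n+2}},
\end{equation}
with equality in the second inequality where $h<h_K$. We say that $K$ is \emph{uniformly convex} if it is a Minkowski summand of a ball, of radius $R_0$ say. Equivalently, every point of $\partial K$ lies on a sphere of radius $R_0$ enclosing $K$. No smoothness is required. Our main result is

\begin{theorem}\label{main}
Let $n\ge2$, let $K\subset\R^{n+1}$ be uniformly convex, and let $L$ be any maximizer in $K$. Then $\partial L$ is $C^{1,1}$ and uniformly convex. More precisely,
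$$C^{-1}I\le \nabla^2h_L+h_LI\le CI\quad\text{on }\Sn$$
in the sense of distributions, where $C$ depends only on $n$, $R_0$ and the inradius of $K$.
\end{theorem}

For a general enclosing body the same estimates give

\begin{theorem}\label{free}
Let $n\ge2$ and let $L$ be any maximizer in a convex body $K\subset\R^{n+1}$. On the set $\{h_L<h_K\}$ the function $h_L$ is real analytic and $\nabla^2h_L+h_LI>0$. In particular $\partial L\setminus\partial K$ is an analytic affine maximal hypersurface with positive curvature. If $\partial K$ is $C^1$, so is $\partial L$.
\end{theorem}

\begin{theorem}\label{generic}
For every $n\ge2$, the convex bodies in $\R^{n+1}$ which contain exactly one maximizer form a dense $G_\delta$ set for the Hausdorff metric.
\end{theorem}

Theorem \ref{generic} is a partial answer to B\'ar\'any's question: we do not prove uniqueness for every $K$. Nor do we decide whether maximizers are $C^1$ when $K$ has corners.

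We now describe the proof. We follow the scheme by which Li, Lian and Sheng \cite{LLS}, after Chen, Han, Li and Sheng \cite{CHLS}, treated the generalized Abreu equation $\sum U^{ij}\mathbb F_{ij}=-A\mathbb D$ in all dimensions. One passes to the Legendre transform, whose sections are under control, bounds the determinant there from both sides, and applies the theory of Caffarelli and Guti\'errez. For a closed hypersurface the Legendre transform is the support function.

The new difficulty is that the left side of the differential inequality in \eqref{VI} is only a measure. In Section \ref{S2} we approximate a given maximizer by smooth solutions of a penalized equation. In Section \ref{S3} we bound their determinants uniformly, also across the contact set. In Section \ref{S4} we show that these bounds and the \emph{sign} in \eqref{VI} control the Hessian. This is a nonlinear counterpart of the $C^{1,1}$ estimate for the biharmonic obstacle problem \cite{Fr}, \cite{CF}. The theorems are proved in Section \ref{S5}.

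\section{The penalized functional}\label{S2}

\subsection{Notation and known results}

Throughout, $n\ge2$, $\theta=\frac1{n+2}$, $a=1-\theta$, and repeated indices are summed. Let $\sigma_L$ be the surface area measure of a convex body $L$, and $f$ the density of its absolutely continuous part. With $\kappa$ the Gauss curvature, the affine surface area is
$$\Omega(L)=\int_{\partial L}\kappa^{\theta}\,d\mc H^n=\int_{\Sn}f^{a}\,dx.$$
It is upper semicontinuous, homogeneous of degree $na$, and satisfies
\begin{equation}\label{iso}
\Omega(L)\le C_n|L|^{n\theta};
\end{equation}
see \cite[Section 10.5]{S1}. Hence maximizers exist. The maximal value $\Omega^*(K)$ is monotone and homogeneous, and therefore continuous in $K$.

We call $L$ \emph{smooth} if $h$ is smooth and $r=r[h]:=\nabla^2h+hI>0$. Then $f=\det r$, and $X=\nabla h+hx$ is the boundary point with normal $x$. Let $(r^{ij})$ be the inverse of $r$ and put
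$$\phi=f^{-\theta},\qquad \mc Lv=fr^{ij}(v_{ij}+v\delta_{ij}),\qquad H=\mc L\phi/f.$$
The operator $\mc L$ is the linearization of $h\mapsto f$, and $\mc Lh=nf$. It is elliptic and self-adjoint, and its kernel consists of the linear functions. Up to a constant factor $H$ is the affine mean curvature. Since $\nabla r$ is totally symmetric,
\begin{equation}\label{X}
\nabla\tfrac12|X|^2=r\nabla h,\qquad r^{ij}\big(\tfrac12|X|^2\big)_{ij}=\nabla h\cdot\nabla\log f+\tr r-nh.
\end{equation}
Let $E$ be an ellipsoid and $\beta>0$. If $v\le\beta(h-h_E)$, with equality at some point, then at that point the arithmetic-geometric mean inequality gives
\begin{equation}\label{touch}
\mc Lv/f\le n\beta\big(1-(f_E/f)^{1/n}\big).
\end{equation}

Given $x_0\in\Sn$, choose coordinates with $x_0=(0,1)$, and extend functions on $\Sn$ homogeneously of degree one. The \emph{chart at $x_0$} consists of the functions
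$$u(\xi)=h(\xi,1)-X(x_0)\cdot(\xi,1),\qquad w(\xi)=\phi(\xi,1),\qquad \xi\in\R^n.$$
We have $u\ge u(0)=0$, $D^2u(0)=r(x_0)$, and
\begin{equation}\label{chart}
\det D^2u=w^{-(n+2)}=(1+|\xi|^2)^{-\frac{n+2}2}f,\qquad u^{ij}\partial_{ij}\big(v(\xi,1)\big)=\mc Lv/f.
\end{equation}
Here $f$ and $\mc Lv$ are evaluated at the unit vector in the direction $(\xi,1)$. In particular $u^{ij}w_{ij}=H$. Write $S_t=\{u<t\}$. By convexity $S_{bt}\subset bS_t$ for $b\ge1$, so all these sections are bounded.

We shall use the following results; see also \cite{Fi}.

\smallskip\noindent
{\bf (R1)} (\cite{S1}, \cite{CY}.) A measure on $\Sn$ with barycenter $0$, not supported in a great subsphere, is the area measure of a unique convex body with centroid $0$. The body depends continuously on the measure, for the weak topology. It is smooth if the measure has a smooth positive density.

\smallskip\noindent
{\bf (R2)} (John's lemma and Alexandrov's estimate.) Suppose $0<\lambda\le\det D^2u\le\Lambda$ in $S_t$. Then $|S_t|$ is comparable to $t^{n/2}\lambda^{-1/2}$. After a linear change of variables and division of $u$ by $t$, we have $B_1\subset S_1\subset B_C$ and $C^{-1}\le\det D^2u\le C$. The distance from $S_{1/2}$ to $\partial S_1$ is then at least $C^{-1}$, and $|Du|\le C$ in $S_{1/2}$. The constants depend only on $n$ and $\Lambda/\lambda$. We call this \emph{normalizing} $S_t$.

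\smallskip\noindent
{\bf (R3)} (Caffarelli \cite{C1}, \cite{C2}, \cite{C3}.) Let $0<\lambda\le\det D^2u\le\Lambda$ in Alexandrov's sense in a convex domain. The set where $u$ agrees with a supporting affine function is a point or has no extreme point in the domain. A strictly convex solution is $C^1$, and satisfies interior $C^{2,\alpha}$ estimates where $\det D^2u\in C^\alpha$.

It follows that if $B_\rho\subset L\subset B_R$ and $\lambda\,dx\le\sigma_L\le\Lambda\,dx$, then $\partial L$ and $h$ are $C^1$. By compactness of this class of bodies, there is $t_0=t_0(n,\rho,R,\lambda,\Lambda)>0$ such that $S_{t_0}\subset B_1$ in every chart.

\smallskip\noindent
{\bf (R4)} (Caffarelli--Guti\'errez \cite{CG}; see \cite{TW} for right hand sides.) Let $B_\sigma\subset B_{2\sigma}$ be concentric balls in a normalized section, let $y\in C^2(B_{2\sigma})$, and set $e=\sup|u^{ij}y_{ij}|$. Then
$$\|y\|_{C^\alpha(B_\sigma)}\le C(\sup|y|+e),\qquad \sup_{B_\sigma}y\le C\big(\inf_{B_\sigma}y+e\big)\ \text{ if }y\ge0,$$
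where $\alpha$ and $C$ depend only on $n$, $\Lambda/\lambda$ and $\sigma$. In particular, in the setting of (R2), every $y\ge0$ in $S_t$ satisfies
\begin{equation}\label{har}
\sup_{S_{t/2}}y\le C\Big(\inf_{S_{t/2}}y+t\sup_{S_t}|u^{ij}y_{ij}|\Big).
\end{equation}

\subsection{Smooth approximation of a maximizer}

Approximation by solutions of a penalized equation was used for the affine Plateau problem by Trudinger and Wang \cite{TW}. Here concavity of the functional is not available, so we work with actual maximizers of a penalized functional.

Fix a maximizer $L_*$ in $K$, with support function $h_*$. Comparing with the inball of $K$ and using \eqref{iso}, we see that $|L_*|$ is bounded below. So we may choose the origin with $B_{2\rho}\subset L_*\subset K\subset B_{R-2}$, where $\rho$ and $R$ depend only on $n$ and on the inradius and diameter of $K$.

Let $P_\delta$ be the heat semigroup of $\Sn$. It is an average of rotations, so it preserves support functions. For small $s>0$ put $k=P_\delta h_K+\frac32s^2$, with $\delta$ so small that
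$$h_K+s^2\le k\le h_K+2s^2.$$
This is the support function of a smooth body $K_s$. If $K$ is uniformly convex, then $r[k]\le R_1I$ with $R_1=R_0+2$. Choose a smooth $\eta$ with $h_*\le\eta\le h_*+s$. Fix a smooth $\chi$ on $\R$ with $\chi=0$ on $(-\infty,0]$ and $0<\chi'\le1$ on $(0,\infty)$. For a body $L$ with $d:=k-h>0$ define
$$\mc F(L)=\Omega(L)+s|L|-\mc P(L),\qquad \mc P(L)=\int_{\Sn}\big(\chi(h-\eta)+\mu d^{-n}\big)dx,$$
where $\mu=s^{2n+2}$. For other bodies set $\mc F=-\infty$. The first variation of $\mc P$ has density
$$A=\chi'(h-\eta)+n\mu d^{-n-1}>0.$$
Let $\mc A_s$ be the set of bodies with $\mc F(L)\ge\mc F(L_*)-s^2$.

\begin{lemma}\label{conv}
As $s\to0$, the bodies of $\mc A_s$ converge uniformly to $L_*$. For fixed $s$, there is $c(s)>0$ such that $d\ge c(s)$ for all bodies of $\mc A_s$.
\end{lemma}

\begin{proof}
We have $\mc P(L_*)\le Cs^2$, and $\Omega(L)\le\Omega^*(K_s)\le\Omega(L_*)+Cs^2$. So for $L\in\mc A_s$,
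$$0\le\mc P(L)\le s(|L|-|L_*|)+Cs^2.$$
Any limit as $s\to0$ is therefore contained in $L_*$ and has volume at least $|L_*|$. It equals $L_*$. The second assertion holds because $d$ is uniformly Lipschitz and $\int d^{-n}\le C/\mu$.
\end{proof}

From now on $s<a$ is so small that $B_\rho\subset L\subset B_R$ for all $L\in\mc A_s$.

\begin{lemma}\label{exist}
The functional $\mc F$ attains its maximum at a smooth body $L_s$, and this body satisfies
\begin{equation}\label{EL}
a\,\mc L\phi=A-sf.
\end{equation}
\end{lemma}

\begin{proof}
We impose bounds on $f$ and then show that they are not active. For $N>1$ let
$$\mc C_N=\Big\{g\in L^\infty(\Sn):\ N^{-1}\le g^{-\theta}\le N,\ \int gx\,dx=0\Big\}.$$
Let $L(g)$ be the body with area measure $g\,dx$ given by (R1). Let $F_N$ be the supremum of $\mc F$ over the translates of the bodies $L(g)$, $g\in\mc C_N$. Every body $L$ is a limit of translates of $L(P_\delta\sigma_L)$, whose affine area is at least $\Omega(L)$ by Jensen's inequality. Hence $F_N\uparrow\sup\mc F$. We take $N$ large. In this proof the letters $c,C$ denote constants which may depend on $s$ but not on $N$.

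\smallskip\noindent
{\bf Step 1.} For small $\delta$ we maximize
$$\int g^a+s|L|-\mc P(L),\qquad L=L(P_\delta g)+q,$$
over $g\in\mc C_N$ and $q\in\R^{n+1}$, subject to $d>0$. This quantity is at most $\mc F(L)$, and the lower limit of its supremum as $\delta\to0$ is at least $F_N$. So only bodies of $\mc A_s$ compete. By weak-$*$ compactness and the concavity of $\int g^a$, the maximum is attained. Denote the maximizing density by $g_\delta$ and the corresponding smooth body by $L_\delta$. For this body $f_\delta=P_\delta g_\delta$ and $0<A\le C$.

Variation of $q$ gives $\int Ax=0$. We can therefore solve
$$a\,\mc Lv_\delta=A-sf_\delta.$$
A variation $\dot g$ produces a variation $\dot h$ with $\mc L\dot h=P_\delta\dot g$, by the implicit function theorem. Since $\int(sf_\delta-A)\dot h=-a\int \dot g\,P_\delta v_\delta$, we obtain
$$\int(g_\delta^{-\theta}-P_\delta v_\delta)(g-g_\delta)\le0\quad\text{for all }g\in\mc C_N.$$
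The constraint $\int gx=0$ has a Lagrange multiplier, because $g=1$ satisfies it and lies strictly between the bounds. The multiplier is a linear function, which we absorb into $v_\delta$. Then
$$g_\delta^{-\theta}=\Pi(P_\delta v_\delta),\qquad \Pi(t):=\min\{N,\max\{t,N^{-1}\}\}.$$

\noindent
{\bf Step 2.} Let $\delta\to0$ with $N$ fixed, and put $\tau_\delta=1/\max\{1,\sup|v_\delta|\}$. By \eqref{chart}, (R3) and (R4), the functions $\tau_\delta v_\delta$ are bounded in $C^\alpha$. Along a subsequence, $\tau_\delta\to\tau$, $\tau_\delta v_\delta\to v$ uniformly, and $L_\delta\to L$. The density of $\sigma_L$ lies in $\mc C_N$, and $\mc F(L)=F_N$ by upper semicontinuity.

If $\tau>0$, we replace $(v,\tau)$ by $(v/\tau,1)$ and put $O=\Sn$. If $\tau=0$, then $\sup|v|=1$, and we put $O=\{v\ne0\}$. In the second case $g_\delta$ is eventually locally constant near each compact subset of $O$. So in both cases $f_\delta$ is bounded in $C^\alpha_{loc}(O)$. By (R3) and the Schauder estimates, $h$ and $v$ belong to $C^{2,\alpha}_{loc}(O)$, and in $O$
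$$a\,\mc Lv=\tau(A-sf),\qquad f^{-\theta}=\Pi(v/\tau).$$
Here $v/0=\pm\infty$ according to the sign of $v$.

\smallskip\noindent
{\bf Step 3.} We claim that $v\le C\tau$. Let $\beta=\max v/(h-\rho/2)$. We may assume $\beta>\tau$. The maximum is then attained in $O$, and \eqref{touch} with $E=B_{\rho/2}$ gives $f\ge(\rho/4)^n$ at that point. For large $N$ this forces $\tau=1$ and $v\le C$ there. Thus $\beta\le C\tau$.

\smallskip\noindent
{\bf Step 4.} We claim that $v\ge\tau/(2N)$. We may assume $m:=\tau/N-\min v>0$. The map $X$ is continuous by (R3). Put $\gamma=m\rho/R^3$, and let $\beta$ be the least number such that
$$W=v-\frac\tau N-\frac\gamma2|X|^2+\beta h\ge0\quad\text{on }\Sn.$$
Then $m/R\le\beta\le2m/\rho$. At a zero of $W$ we have $v-\tau/N\le-m\rho/(2R)<0$. Near this point $f\equiv N^{n+2}$, so $h$ is smooth. At this point \eqref{X} gives
$$0\le\mc LW\le C\tau-\gamma f(\tr r-nR)+n\beta f.$$
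That is, $mf(\tr r-C)\le C\tau$. Since $\tr r\ge nf^{1/n}\ge N$, the claim follows for large $N$.

\smallskip
Steps 3 and 4 exclude $\tau=0$. So $\tau=1$ and $f^{-\theta}\le2v$. At a minimum point of $v$,
$$C\ge\mc Lv\ge vf\tr r^{-1}\ge nvf^{\frac{n-1}n}\ge c\,v^{1-\frac{(n+2)(n-1)}n}.$$
The exponent is negative, so $c\le v\le C$ everywhere. For large $N$ we conclude that $\phi=v$, that \eqref{EL} holds, and, by the Schauder estimates, that $L$ is smooth. Finally $f$ lies in a class $\mc C_{N_0}$ independent of $N$. Hence $F_N$ is eventually constant, and $\mc F(L)=\sup\mc F$.
\end{proof}

The function $A$ need not stay bounded as $s\to0$. The next lemma provides a substitute.

\begin{lemma}\label{barrier}
If $K$ is uniformly convex, then $A\le C/d$ for the body $L_s$, where $C$ depends only on $n$, $\rho$, $R$ and $R_1$.
\end{lemma}

\begin{proof}
Let $d_0=d(x_1)$ be the minimum of $d$. It is enough to prove $\mu d_0^{-n}\le C$, and we may assume $d_0<\rho/5$. Move the origin to the point of $\partial K_s$ with normal $x_1$; this does not change $d$. The body $K_s$ lies in the ball of radius $R_1$ about $-R_1x_1$. Since $\nabla d(x_1)=0$, the point $-d_0x_1$ lies in $L_s$. Hence
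$$k\ge0,\qquad d(x)\le d_0+\tfrac12R_1|x-x_1|^2.$$

Compare $L_s$ with $L'=\{p\in L_s: p\cdot x_1\le-5d_0\}$. A point $p\in L'$ with $p\cdot x_1=-z$ is within $\sqrt{2R_1z}$ of the axis $\R x_1$. So for $|x-x_1|\le c\sqrt{d_0}$ we have $p\cdot x\le-4z/5\le-4d_0$. For these $x$,
$$d(x)\le2d_0,\qquad k(x)-h_{L'}(x)\ge4d_0.$$
The integrand of $\mc P$ increases with $h$, so $\mc P(L_s)-\mc P(L')\ge c\mu d_0^{-n}d_0^{n/2}$. The removed cap has volume at most $Cd_0^{(n+2)/2}$. By \eqref{iso}, the loss in $\Omega+s|\cdot|$ is at most $Cd_0^{n/2}$. The inequality $\mc F(L')\le\mc F(L_s)$ now proves the lemma.
\end{proof}

\section{Estimates of the Determinant}\label{S3}

In this section and the next, $L$ is a smooth body with
\begin{equation}\label{stand}
B_\rho\subset L\subset B_R,\qquad H\ge-1.
\end{equation}
By \eqref{EL}, the bodies $L_s$ satisfy these conditions.

\subsection{The lower bound}

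We use an affine invariant form of a test function of Tso \cite{Ts}.

\begin{lemma}\label{lower}
For every convex body $Z\subset L$ there is a point $q\in Z$ such that
$$\phi(x)\le C(n,R)\,|Z|^{-2\theta}\big(h(x)-q\cdot x\big)\quad\text{on }\Sn.$$
In particular $f\ge c(n,\rho,R)>0$.
\end{lemma}

\begin{proof}
By John's lemma $Z\supset q+2E$, where $E$ is a centered ellipsoid with $|E|\ge c_n|Z|$. Translate so that $q=0$. Then $h-h_E\ge h_E$. Let $\beta=\max\phi/(h-h_E)$. If $\beta\le1$, we are done, since $|Z|\le|B_R|$. Otherwise \eqref{touch} gives $f\ge2^{-n}f_E$ at the maximum point. For an ellipsoid, $f_E=(|E|/|B_1|)^2h_E^{-(n+2)}$. So at that point $\phi\le C|E|^{-2\theta}h_E$, and therefore $\beta\le C|Z|^{-2\theta}$. For the last assertion take $Z=L$.
\end{proof}

\subsection{The upper bound}

We begin with an interior estimate. It is a version on the sphere of the determinant estimates in \cite[Section 3.2]{LLS}.

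\begin{lemma}\label{interior}
Let $k'$ be a smooth support function of a body in $B_R$. Suppose that $\mc L\phi\le b$ on $D=\{h<k'\}$. Then
$$\phi\ge c\,(k'-h)^2\quad\text{in }D,$$
where $c>0$ depends only on $n$, $\rho$, $R$ and $b$.
\end{lemma}

\begin{proof}
Put $\mc Dv=r^{ij}(v_{ij}+2h_iv_j/h)$, so that $\mc L(hv)/f=nv+h\mc Dv$. Let $y=\phi/h$ and $\zeta=k'/h-1$. In $D$, by Lemma \ref{lower} and \eqref{X},
$$\frac{\mc Dy}y\le b\phi^{n+1}\le C,\qquad \mc D\zeta\ge-C,\qquad \zeta+|\nabla\zeta|\le C,$$
$$\mc D\big(\tfrac12|X|^2\big)\ge\tr r-C-C|\nabla\log y|.$$
For a constant $\gamma\in(0,1)$ consider
$$G=\log y-2\log\zeta-\tfrac\gamma2|X|^2.$$
It tends to $+\infty$ at $\partial D$, so it has a minimum in $D$. At that point
$$\nabla\log y=2\nabla\log\zeta+\gamma r\nabla h.$$
Writing $\|p\|^2=r^{ij}p_ip_j$, we get
$$2\|\nabla\log\zeta\|^2\le\|\nabla\log y\|^2+\gamma^2R^2\tr r,\qquad |\nabla\log y|\le C/\zeta+\gamma R\tr r.$$
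Therefore
\begin{align*}
0\le\mc DG&=\frac{\mc Dy}y-\|\nabla\log y\|^2-\frac{2\mc D\zeta}\zeta+2\|\nabla\log\zeta\|^2-\gamma\mc D\big(\tfrac12|X|^2\big)\\
&\le C/\zeta-(\gamma-C\gamma^2)\tr r.
\end{align*}
Choose $\gamma$ with $C\gamma\le\frac12$. Then $\tr r\le C/\zeta$, so $\phi\ge c\zeta^{n\theta}\ge c\zeta^2$ at the minimum point. Thus $G\ge-C$ in $D$.
\end{proof}

Next we prove an estimate which holds across the contact set. We start at the point where $f$ is largest, and enlarge a section until $f$ has dropped by a fixed factor. Lemma \ref{lower} controls $f$ on a still larger section, so the Harnack inequality is available there.

\begin{lemma}\label{upper}
There is $\varepsilon_0=\varepsilon_0(n,R)\in(0,1)$ with the following property. Let $k$ be the support function of a smooth body with $r[k]\le R_1I$. Suppose that $d=k-h>0$ and
$$-\varepsilon_0f\le\mc L\phi\le b/d\quad\text{on }\Sn.$$
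Then $f\le C(n,R,R_1,b)$.
\end{lemma}

\begin{proof}
Let $m=\phi(x_0)$ be the minimum of $\phi$. We must bound $m$ from below. In the chart at $x_0$ we have $w\ge m\sqrt{1+|\xi|^2}$ and $w(0)=m$. Hence
$$T=\sup\{t:\ w\le2m\text{ in }S_t\}$$
is positive and finite, and $w=2m$ at some point of $\partial S_T$. In $S_T$ the determinant $\det D^2u$ is comparable to $m^{-(n+2)}$. So (R2) applies with constants depending only on $n$.

Let $Z\subset L$ be the convex hull of the boundary points $X(\xi')$, $\xi'\in\bar S_{T/2}$. These points form a piece of $\partial Z$. By \eqref{iso}, \eqref{chart} and (R2),
$$C|Z|^{n\theta}\ge\Omega(Z)\ge\int_{S_{T/2}}(\det D^2u)^a\,d\xi\ge c\,m^{-(n+1)}\,T^{\frac n2}m^{\frac{n+2}2}.$$
Thus
\begin{equation}\label{Z}
|Z|\ge c\,(T/m)^{\frac{n+2}2},\qquad\text{and in particular}\quad T\le Cm.
\end{equation}
For $\xi\in S_{4T}\subset4S_T$ and $\xi'\in\bar S_{T/2}$, normalizing $S_T$ shows that
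$$h(\xi,1)-X(\xi')\cdot(\xi,1)=u(\xi)-u(\xi')-Du(\xi')\cdot(\xi-\xi')\le CT.$$
Taking convex combinations, we obtain
\begin{equation}\label{slab}
h(\xi,1)-p\cdot(\xi,1)\le CT\qquad\text{for }\xi\in S_{4T},\ p\in Z.
\end{equation}
Lemma \ref{lower}, \eqref{Z} and \eqref{slab} now give
\begin{equation}\label{two}
m\le w\le C(n,R)\,m\quad\text{in }S_{4T}.
\end{equation}
There are two cases.

\smallskip\noindent
{\bf Case 1.} $d(x_1)\le T$ for a unit vector $x_1$ corresponding to a point of $S_{4T}$. By \eqref{slab}, $k(x_1)-p\cdot x_1\le CT$ for all $p\in Z$. So $Z$ lies in a cap of height $CT$ of a ball of radius $R_1$, and $|Z|\le CR_1^{n/2}T^{(n+2)/2}$. By \eqref{Z}, $m\ge c$.

\smallskip\noindent
{\bf Case 2.} $d>T$ throughout $S_{4T}$. By \eqref{chart} and \eqref{two}, $f\ge\det D^2u\ge cm^{-(n+2)}$ there. Hence
$$-\varepsilon_0\le u^{ij}w_{ij}\le Cb\,m^{n+2}/T\quad\text{in }S_{4T}.$$
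Because of \eqref{two}, we may apply \eqref{har} in $S_{4T}$ to the nonnegative function $w-m$, which vanishes at $0$. Using $T\le Cm$ we get
$$m\le\sup_{S_{2T}}(w-m)\le C\varepsilon_0m+Cb\,m^{n+2},$$
with $C=C(n,R)$. If $C\varepsilon_0\le\frac12$, it follows that $m\ge c$.
\end{proof}

\section{Hessian estimates in sections}\label{S4}

The purpose of this section is the following theorem. It assumes no upper bound for $H$, so we have no modulus of continuity for $f$.

\begin{theorem}\label{hess}
Let $L$ be a smooth body satisfying \eqref{stand} and $0<\lambda\le f\le\Lambda$. Then $C^{-1}I\le r\le CI$, where $C$ depends only on $n,\rho,R,\lambda$ and $\Lambda$.
\end{theorem}

We shall show that the mean oscillations of the determinant over a geometric sequence of sections have a bounded sum. We then compare $u$ with solutions of equations with constant right side, as in Caffarelli \cite{C2} and Jian--Wang \cite{JW}. The oscillation is measured in $L^1$, as in the linear theory of Dong and Kim \cite{DK}, so we need two estimates in that norm.

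In the next two lemmas $u$ is smooth near $\bar S_t$, and $\lambda\le\det D^2u\le\Lambda$ in $S_t$. Constants depend only on $n,\lambda,\Lambda$. Now $(U^{ij})$ denotes the cofactor matrix of $D^2u$. It is divergence free, so $U^{ij}\partial_{ij}$ is self-adjoint.

\begin{lemma}\label{weak}
If $y\ge0$ is smooth in $\bar S_t$ and $U^{ij}y_{ij}\le0$, then
$$\frac1{|S_{t/4}|}\int_{S_{t/4}}y\le C\inf_{S_{t/4}}y.$$
\end{lemma}

\begin{proof}
Normalize $S_t$, so that $t=1$. Let $\mc G$ be the Green function of $-U^{ij}\partial_{ij}$ in $S_1$. We first check that
\begin{equation}\label{green}
\mc G\ge c\quad\text{on }S_{1/2}\times S_{1/2}.
\end{equation}
Bounds of this kind are known, see \cite{Le}. For $\xi\in S_{1/2}$ and a measurable set $E\subset S_1$,
$$n\int_{S_1}\mc G(\xi,\cdot)\det D^2u=1-u(\xi)\ge\tfrac12,\qquad \int_E\mc G(\xi,\cdot)\le C|E|^{1/n}.$$
The second inequality is the Alexandrov--Bakelman--Pucci estimate. Let $E$ be the union of $B_\sigma(\xi)$ and the $\sigma$-neighborhood of $\partial S_1$, with $\sigma$ a small constant. Then $\mc G(\xi,\cdot)\ge c$ at some point of the connected set $S_1\setminus E$. A chain of Harnack inequalities gives $\mc G(\xi,\cdot)\ge c$ on all of this set. The minimum principle extends the bound to $B_\sigma(\xi)$, and \eqref{green} follows.

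Let $\nu=-U^{ij}y_{ij}\ge0$. Since $y(\xi)\ge\int\mc G(\xi,\cdot)\nu$, we have $\int_{S_{1/2}}\nu\le C\inf_{S_{1/4}}y$. In $S_{1/2}$ write $y=y_1+y_2$, where $U^{ij}(y_1)_{ij}=0$ and $y_2=0$ on the boundary. Both terms are nonnegative. By \eqref{har}, $\sup_{S_{1/4}}y_1\le C\inf_{S_{1/4}}y$. Finally,
$$n\int_{S_{1/2}}y_2\det D^2u=\int_{S_{1/2}}(\tfrac12-u)\,\nu\le C\inf_{S_{1/4}}y.$$
Adding the estimates for $y_1$ and $y_2$ proves the lemma.
\end{proof}

\begin{lemma}\label{stab}
Let $c_0\in[\lambda,\Lambda]$, and let $v$ be the convex solution of $\det D^2v=c_0$ in $S_t$, $v=t$ on $\partial S_t$. Then
$$\int_{S_t}|u-v|\le Ct\int_{S_t}|\det D^2u-c_0|.$$
\end{lemma}

\begin{proof}
Put $e=\det D^2u-c_0$. For $\tau\in[0,1]$ solve $\det D^2u_\tau=c_0+\tau e$ with boundary value $t$. The domain is smooth and uniformly convex. So $u_\tau$ is smooth up to the boundary \cite{CNS}, and it is smooth in $\tau$ by the implicit function theorem. The comparison principle gives $0\le t-u_\tau\le(\Lambda/\lambda)^{1/n}t$.

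The derivative $\dot u_\tau$ vanishes on the boundary and satisfies $U_\tau^{ij}(\dot u_\tau)_{ij}=e$. Hence $|\dot u_\tau|\le z$, where $U_\tau^{ij}z_{ij}=-|e|$ and $z=0$ on the boundary. By self-adjointness,
$$n\lambda\int z\le\int z\,U_\tau^{ij}(u_\tau-t)_{ij}=\int(t-u_\tau)|e|\le Ct\int|e|.$$
Integration in $\tau$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hess}]
Work in the chart at an arbitrary point $x_0$. By (R3), $S_{t_0}\subset B_1$, so $w$ and $\det D^2u$ lie between positive constants in $S_{t_0}$. The function $\psi=w+u$ satisfies $u^{ij}\psi_{ij}=H+n>0$. Set
$$t_j=4^{-j}t_0,\qquad \Sigma_j=S_{t_j},\qquad m_j=\sup_{\Sigma_j}\psi,$$
and, for $j\ge1$,
$$\omega_j=m_{j-1}-m_j+t_j,\qquad c_j=m_{j-1}^{-(n+2)}.$$
The numbers $m_j$ decrease and lie between positive constants. Therefore
\begin{equation}\label{sum}
\sum_j\omega_j\le C,\qquad |c_j-c_{j+1}|\le C\omega_j.
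\end{equation}
Apply Lemma \ref{weak} to $m_{j-1}-\psi$ in $\Sigma_{j-1}$. Its infimum over $\Sigma_j$ is $m_{j-1}-m_j$. We obtain
$$\frac1{|\Sigma_j|}\int_{\Sigma_j}|\det D^2u-c_j|\le\frac C{|\Sigma_j|}\int_{\Sigma_j}|w-m_{j-1}|\le C\omega_j.$$
Let $v_j$ solve $\det D^2v_j=c_j$ in $\Sigma_j$, with $v_j=t_j$ on the boundary. By Lemma \ref{stab},
\begin{equation}\label{L1}
\frac1{|\Sigma_j|}\int_{\Sigma_j}|u-v_j|\le Ct_j\omega_j.
\end{equation}
Write $Q_j=D^2v_j(0)$.

\smallskip\noindent
{\bf Claim.} The ellipsoid $\{\xi:Q_j\xi\cdot\xi<t_j\}$ is comparable to $\Sigma_j$, and
\begin{equation}\label{step}
e^{-C(\omega_j+\omega_{j+1})}Q_j\le Q_{j+1}\le e^{C(\omega_j+\omega_{j+1})}Q_j.
\end{equation}

\noindent
{\bf Proof of Claim.} Both assertions are unchanged if we normalize $\Sigma_j$ and rescale $v_j,v_{j+1}$ in the same way as $u$. Then $B_{1/4}\subset\Sigma_{j+1}\subset\Sigma_j\subset B_C$. The two functions have constant boundary values and constant determinants comparable to $1$. By the interior estimates of Pogorelov and Evans--Krylov \cite{Fi}, they are bounded in $C^4(B_{1/8})$, with Hessians between $C^{-1}I$ and $CI$. This proves the first assertion.

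The difference $z=v_j-v_{j+1}$ satisfies
$$a^{pq}z_{pq}=\log(c_j/c_{j+1}),\qquad (a^{pq})=\int_0^1(D^2v_{j+1}+\tau D^2z)^{-1}d\tau.$$
In $B_{1/8}$ this equation is uniformly elliptic, with coefficients bounded in $C^2$. The interior Schauder estimate, \eqref{sum} and \eqref{L1} give
$$|D^2z(0)|\le C\big(\|z\|_{L^1(B_{1/8})}+|\log(c_j/c_{j+1})|\big)\le C(\omega_j+\omega_{j+1}).$$
Since both Hessians are at least $C^{-1}I$, \eqref{step} follows.

\smallskip
By \eqref{sum} and \eqref{step}, $C^{-1}Q_1\le Q_j\le CQ_1$ for all $j$. As $u\le2R|\xi|$, we have $B_{t_1/2R}\subset\Sigma_1\subset B_1$, so $Q_1$ is comparable to $I$. As $u$ is smooth, $t_j^{-1/2}\Sigma_j$ converges to $\{\xi:D^2u(0)\xi\cdot\xi<2\}$. So $Q_j$ is comparable to $D^2u(0)=r(x_0)$ for large $j$. The theorem follows.
\end{proof}

\section{Proof of the Main Theorems}\label{S5}

Let $L_*$ be a maximizer in $K$, and let $L_s$ be the smooth bodies of Lemma \ref{exist}. By Lemma \ref{conv}, $L_s\to L_*$ as $s\to0$.

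\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{EL} and Lemma \ref{barrier}, the body $L_s$ satisfies
$$-\frac saf\le\mc L\phi\le\frac Cd.$$
For small $s$, Lemmas \ref{lower} and \ref{upper} give $C^{-1}\le f\le C$. Theorem \ref{hess} then gives $C^{-1}I\le r\le CI$. The constants depend only on $n$, $R_0$ and the inradius of $K$. The inequalities say that $h-C^{-1}|x|$ and $C|x|-h$ are convex in $\R^{n+1}$, so they pass to the limit. Thus $L_*$ has a ball of radius $C^{-1}$ as a summand, and is itself a summand of a ball of radius $C$. Its boundary is therefore $C^{1,1}$ and uniformly convex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Let $\Gamma=\{x\in\Sn:h_*=h_K\}$. For $\delta\in(0,1)$ put $k'=(1-\delta)k$. Where $h_{L_s}<k'$ we have $d\ge\delta\rho$, so $A\le2$ for small $s$. By Lemmas \ref{lower} and \ref{interior}, on each compact subset of $\Sn\setminus\Gamma$ the bodies $L_s$ satisfy
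\begin{equation}\label{loc}
C^{-1}\le f\le C,\qquad |H|\le C,
\end{equation}
uniformly for small $s$. Hence $\sigma_{L_*}$ is locally comparable to $dx$ outside $\Gamma$.

\smallskip\noindent
{\bf Claim.} If the normal cone $N$ of $L_*$ at a boundary point $p$ is not a ray, then $h_K(x)=p\cdot x=h_*(x)$ for all $x\in N$.

Indeed, by (R3) every extreme ray of $N$ meets $\Sn$ in $\Gamma$. So $h_K(x)=p\cdot x$ on these rays. The cone $N$ contains no line, so it is generated by its extreme rays. Sublinearity gives $h_K(x)\le p\cdot x$ on $N$, and the reverse inequality holds because $p\in K$.

\smallskip
If $\partial K$ is $C^1$, the claim shows that every normal cone of $L_*$ is a ray. So $\partial L_*$ is $C^1$.

Now let $K$ be arbitrary, let $x_0=(0,1)\notin\Gamma$, and let $p\in\partial L_*$ have normal $x_0$. By the claim, the function $h_*(\xi,1)-p\cdot(\xi,1)$ vanishes only at $\xi=0$. A small sublevel set of it is therefore compact and avoids $\Gamma$. For small $s$, the corresponding sublevel sets for $L_s$ are sections which lie between two fixed balls about $0$, and \eqref{loc} holds in them. By (R4), the functions $w$ are bounded in $C^\alpha$ near $0$. By (R3), the support functions are bounded in $C^{2,\alpha}$. The equation $u^{ij}w_{ij}=H$ then bounds $w$ in $W^{2,q}$ for every finite $q$.

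It follows that near $x_0$ we have $h_*\in C^{3,\alpha}$, $r[h_*]>0$ and $\phi\in W^{2,q}$. If $\zeta$ is smooth and supported near $x_0$, then $h_*+t\zeta$ is the support function of a body in $K$ for small $|t|$. Maximality gives $\int\phi\,\mc L\zeta=0$, that is, $\mc L\phi=0$. By the Schauder estimates $h_*$ is smooth near $x_0$. It solves an analytic elliptic equation of fourth order, so it is analytic \cite{Mo}.

Finally, every normal of $L_*$ at a point of $\partial L_*\setminus\partial K$ lies outside $\Gamma$. Near such a point $\partial L_*$ is parametrized by the analytic immersion $X$, and $H=0$.
\end{proof}

The last proof derives generic uniqueness from unique continuation, an idea which Morgan \cite{Mg} used for area minimizing surfaces.

\begin{proof}[Proof of Theorem \ref{generic}]
Since $\Omega^*$ is continuous and $\Omega$ is upper semicontinuous, a limit of maximizers in bodies $K_j\to K$ is a maximizer in $K$. So the Hausdorff diameter of the set of maximizers is upper semicontinuous in $K$, and its zero set is a $G_\delta$. It remains to prove density.

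Let $K$ contain $0$ in its interior, and let $\varepsilon\in(0,1)$. Among the convex bodies $K'$ with
$$(1-\varepsilon)K\subset K'\subset K,\qquad \Omega^*(K')=\Omega^*(K),$$
choose one of least volume. We show that it contains only one maximizer.

Let $L$ be a maximizer in $K'$. It is also a maximizer in $K$. The body $\conv\big((1-\varepsilon)K\cup L\big)\subset K'$ satisfies the two conditions above, so it equals $K'$. That is,
$$h_{K'}=\max\{(1-\varepsilon)h_K,\ h_L\}.$$
Consequently $h_L=h_{K'}$ on the open set $O=\{h_{K'}>(1-\varepsilon)h_K\}$, and
$$\Gamma:=\{h_L=h_K\}=\{h_{K'}=h_K\}\subset O.$$
Neither $O$ nor $\Gamma$ depends on $L$. The set $\Gamma$ is not empty, since otherwise $L$ could be dilated inside $K$. So every component of $\Sn\setminus\Gamma$ has a boundary point in $\Gamma$, and therefore meets $O$.

By Theorem \ref{free}, applied in $K$, the support functions of any two maximizers in $K'$ are analytic in $\Sn\setminus\Gamma$. They agree on $O$, hence on every component of $\Sn\setminus\Gamma$, and hence on $\Sn$. Since $\varepsilon$ is arbitrary, the proof is complete.
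\end{proof}

\end{document}
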